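\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\calF}{\mathcal F}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Wall crossing for cubic surface pairs via twisted periods and complex hyperbolic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

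\begin{abstract}
For each rational number $0<a<1/3$ we attach a Hodge structure of signature $(1,7)$ to a smooth cubic surface with a transverse plane. The period map is a local isomorphism from the moduli space of these pairs to the complex $7$-ball. We prove that the completion of the resulting metric is the moduli space of GIT stable pairs of slope $(1-3a)/(1+a)$, and that the strictly semistable points lie at infinite distance. Thus every K-moduli space of cubic surfaces with an anticanonical divisor is recovered from a period map. The monodromy group is discrete exactly for $a=1/6$ and $a=1/4$. In these cases the GIT quotient is the Baily--Borel compactification of an arithmetic ball quotient, over the Eisenstein and the Gaussian integers respectively.
\end{abstract}

\maketitle

\section*{Introduction}

A moduli space of pairs has many compactifications, depending on the coefficient given to the boundary divisor. For weighted points on $\bP^1$, Hodge theory sees all the GIT compactifications. Deligne and Mostow \cite{DM} attach a period map with values in a complex ball to every choice of weights, and the completion of the induced metric is the space of stable configurations, whether or not the monodromy is discrete \cite{Thurston}. In higher dimension one usually has a single period map. It accounts for one compactification, and the others are reached by birational modifications (see \cite{Looijenga}, and \cite{HM} for a recent example). Here we show that the whole Deligne--Mostow--Thurston picture holds for cubic surface pairs.

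Let $\calM$ be the $7$-dimensional moduli space of pairs $(S,\Pi)$, where $S=(f=0)\subset\bP^3$ is a smooth cubic surface and $\Pi=(l=0)$ is a plane such that $E=S\cap\Pi$ is smooth. Gallardo and Martinez-Garcia \cite{GMG} classified its GIT compactifications. They depend on a slope $0<t<1$, with walls at
$$
t=\tfrac15,\ \tfrac13,\ \tfrac37,\ \tfrac59,\ \tfrac9{13},
$$
and they are exactly the K-moduli spaces of the log Fano pairs $(S,cE)$ \cite{GMGS,MPZ}. It is suggested in \cite{GMG} that one of them should have a Hodge theoretic description. Casalaina-Martin and Zhang \cite{CMZ}, following \cite{LPZ}, studied $\calM$ through the Eckardt cubic threefold $f+lx_4^2=0$. They proved that the anti-invariant part of its intermediate Jacobian determines the pair. Their period map has a target of dimension $10$, so it does not uniformize $\calM$.

The Hodge structure of \cite{CMZ} is the member $a=1/2$ of a family. For $a\in\bQ$ consider the multivalued $3$-form
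$$
\omega_a=\frac{\Omega}{f^{1+a}\,l^{1-3a}}
$$
on $\bP^3-(S\cup\Pi)$, where $\Omega$ is the standard generator of $K_{\bP^3}(4)$. It defines a class in a twisted cohomology group $H_a$. For $0<a<1/3$ this group carries a Hermitian form of signature $(1,7)$, for which $\omega_a$ is positive. We obtain a multivalued period map $\calP_a$ from $\calM$ to the ball $\bB^7$, with monodromy group $\Gamma_a\subset \mathrm{PU}(1,7)$. Write $\Mbar_a$ for the GIT quotient of slope
$$
t=\frac{1-3a}{1+a},
$$
and $\calM_a\subset\Mbar_a$ for its stable locus. In this parameter the walls are $a=\frac14,\frac15,\frac16,\frac18,\frac1{12}$. These are the reciprocals of the Coxeter numbers of $A_3$, $A_4$, $A_5$ and $D_4$, $D_5$, $E_6$.

\begin{theorem}[Proposition \ref{P:local}, Theorem \ref{T:completion}, Proposition \ref{P:angles}, uniformization]\label{T:main1}
Let $0<a<1/3$ be rational. The period map $\calP_a$ is a local isomorphism from the orbifold $\calM$ to $\bB^7$. The induced complex hyperbolic metric $g_a$ has finite volume, and the identity of $\calM$ extends to a homeomorphism from the metric completion of $(\calM,g_a)$ onto $\calM_a$. The cone angle is $\pi(1-2a)$ along the divisor where $S$ is singular, and $4\pi a$ along the divisor where $E$ is singular.
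\end{theorem}

The set $\Mbar_a-\calM_a$ is finite, and we call its points \emph{cusps}. By \cite[Thm.~1.1]{MPZ}, the K-moduli space with coefficient $c$ is the GIT quotient of slope $9c/(8+c)$. Hence:

\begin{corollary}\label{C:K}
For every rational $0<c<1$, the K-moduli space of the pairs $(S,cE)$ is obtained by adding finitely many cusps to the metric completion of $(\calM,g_a)$, where $a=(2-2c)/(6+3c)$.
\end{corollary}

The main step is to show that stability can be read off from the Hodge norm of $\omega_a$.

\begin{theorem}[Theorem \ref{T:criterion}, Hodge theoretic stability criterion]\label{T:main2}
Let $0<a<1/3$ be rational. Let $(f_s,l_s)$ be a holomorphic family of nonzero forms over a disc, defining smooth pairs for $s\neq0$. As $s\to0$, the function $\|\omega_a\|^2$ is bounded, grows like $-\log|s|$, or grows at least like a negative power of $|s|$, according as $(f_0,l_0)$ is stable, strictly semistable, or unstable for the slope $(1-3a)/(1+a)$.
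\end{theorem}

We also determine when the uniformization is global.

\begin{theorem}[Theorems \ref{T:ball} and \ref{T:discrete}, ball quotients]\label{T:main3}
The group $\Gamma_a$ is discrete if and only if $a=1/6$ or $a=1/4$. It is then an arithmetic lattice, defined over $\bZ[e^{2\pi i/3}]$ and $\bZ[i]$ respectively, and $\calP_a$ induces isomorphisms
$$
\calM_a\cong\bB^7/\Gamma_a,\qquad \Mbar_a\cong(\bB^7/\Gamma_a)^{*},
$$
where the star denotes the Baily--Borel compactification.
\end{theorem}

This is a Torelli theorem, with surjectivity, relative to the monodromy group. We do not compute the index of $\Gamma_a$ in the full unitary group of the Hermitian lattice.

The value $a=1/6$ is the one accessible to earlier methods. There $H_a$ occurs in the cohomology of the cubic fourfold $f+lx_4^2+x_5^3=0$, and the ball quotient is in substance a special case of the results of Allcock--Carlson--Toledo \cite{ACT3} and Yu--Zheng \cite{YZ}; see also \cite{ACT2,LPZ}. To our knowledge all other values of $a$, including the Gaussian case, are new. Twisted periods of singularities go back to Givental \cite{Givental}. Families of complex hyperbolic structures on complements of linear and toric mirror arrangements were constructed by Couwenberg--Heckman--Looijenga \cite{CHL} and Shen \cite{Shen}. Since $\calM$ parameterizes smoothings of the singularity $\widetilde E_6$, Theorem \ref{T:main1} can be viewed as an elliptic counterpart of their work. The relation between the walls and the weights of the ADE singularities was observed in \cite[Thm.~1.2]{GMG}. For a single hypersurface, GIT stability is related to Hodge theory by Park \cite{Park}.

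\smallskip

We now describe the proof. The exponent of $f$ in $\omega_a$ is larger than $1$, so $\omega_a$ is not square integrable, and the theory of log Calabi--Yau pairs does not apply directly. We project $S$ from a point of $E$, as in \cite[\S3]{CMZ}, obtaining a plane quartic with a bitangent and a line. This turns $\|\omega_a\|^2$ into a convergent integral over $\bP^2$, and H\"older's inequality shows that $\log\|\omega_a\|^2$ is a \emph{convex function of $a$}. A given pair is semistable for an interval of values of $a$, so it suffices to bound the growth of the norm at the two ends of that interval. At each end, semipositivity of the Hodge bundle allows us to replace the pair by a much simpler one with the same image in the GIT quotient. We therefore never compute periods near the most degenerate pairs. The argument needs the whole family, even if one is interested in a single value of $a$.

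\smallskip

The paper is organized as follows. Section \ref{S:GIT} recalls the GIT quotients, and Section \ref{S:period} constructs the period maps. The integral formula is proved in Section \ref{S:norm}. Sections \ref{S:deg}, \ref{S:completion} and \ref{S:ball} prove Theorems \ref{T:main2}, \ref{T:main1} and \ref{T:main3}, in that order. All varieties are complex, and $a$ is always rational.

\section{Cubic surface pairs and their GIT quotients}\label{S:GIT}

In this section we fix notation and state the results of \cite{GMG} that we use.

\subsection{The parameter space}
Let $\bA\cong\bC^{20}\times\bC^4$ be the space of pairs $x=(f,l)$ of a cubic form and a linear form in $x_0,\dots,x_3$, and let $G=\mathrm{SL}_4$. A pair is \emph{smooth} if $S$ and $E$ are smooth. The set $\bA^\circ$ of smooth pairs is the complement of two irreducible hypersurfaces
$$
D_S=(\Delta_S=0),\qquad D_E=(\Delta_E=0).
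$$
Here $\Delta_S$ and $\Delta_E$ are the discriminants of $S$ and $E$, of bidegrees $(32,0)$ and $(12,12)$.

For $0\le a\le 1/3$ let $\Mbar_a$ be the GIT quotient of $\bP^{19}\times\bP^3$ by $G$ with respect to $\calO(1+a,1-3a)$. This $\bQ$-line bundle descends to an ample $\bQ$-line bundle $\lambda_a$ on $\Mbar_a$. We speak of $a$-stable and $a$-semistable pairs. By the general theory \cite{DH}, the values of $a$ for which a given pair $x$ is semistable form a closed interval $J(x)$, whose ends are walls, $0$, or $1/3$. Stability is open in $a$. So if an end of $J(x)$ lies in $(0,1/3)$, then $x$ is strictly semistable there.

\subsection{Stable pairs and cusps}
We write $h$ for the Coxeter number of an ADE singularity.

\begin{theorem}[{\cite[\S1, Thms.~2.1 and 2.2]{GMG}}]\label{T:GMG}
The walls are $a=\frac14,\frac15,\frac16,\frac18,\frac1{12}$.
\begin{enumerate}
\item The space $\Mbar_0\cong\bP^1$ is the GIT quotient of plane cubics, and for a $0$-semistable pair the curve $E$ is at worst nodal. The space $\Mbar_{1/3}$ is the GIT quotient of cubic surfaces, and a pair is $\frac13$-semistable if and only if $S$ has at worst $A_1$ and $A_2$ singularities.
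\item Let $0<a<1/3$. A pair with $E$ smooth is $a$-stable if and only if all singularities of $S$ are ADE with $h<1/a$. A pair with $S$ smooth and $E$ nodal is $a$-stable. For an $a$-stable pair, every singular point of $S$ on $\Pi$ is of type $A_1$.
\item Let $0<a<1/3$. One cusp of $\Mbar_a$ is represented by $x_\infty=(x_0x_1x_2+x_3^3,\,x_3)$. There are further cusps only if $a$ is a wall: two if $a=1/6$, and one otherwise. Each is represented by a pair whose surface has ADE singularities with largest Coxeter number $1/a$.
\end{enumerate}
\end{theorem}

We need representatives of the cusps for which $E$ is irreducible.

\begin{lemma}\label{L:reps}
The cusp of $x_\infty$ is represented by a semistable pair in which $S$ has ADE singularities, $E$ is integral, and $\Pi$ contains an $A_2$ point of $S$. Every other cusp of $\Mbar_a$ is represented by a semistable pair in which $E$ is smooth and $S$ has ADE singularities with largest Coxeter number $1/a$.
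\end{lemma}

\begin{proof}
Take the representative in Theorem \ref{T:GMG}(3), fix $S$, and move $\Pi$. In the first case, keep $\Pi$ through one of the $A_2$ points. The semistable members of this family form a nonempty irreducible open subset. The general member is not stable by Theorem \ref{T:GMG}(2), so no member is. Since there are finitely many cusps, all semistable members have the same image. A general one has the required properties.
\end{proof}

\section{The twisted period map}\label{S:period}

Here we construct the period maps and prove that they are local isomorphisms. From now on $0<a<1/3$, unless stated otherwise.

\subsection{The Hodge structure}
For a smooth pair put $D=S+\Pi$, $U=\bP^3-D$, and $F=f/l^3\colon U\to\bC^*$. Define
$$
H_a=H^3\bigl(\Omega^\bullet(U),\ d-a\,dF/F\bigr).
$$
We regard an algebraic form $\phi$ on $U$ as the multivalued form $F^{-a}\phi$. Thus $\omega_a$ is the class of $\Omega/(fl)$.

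The corresponding rank one local system has nontrivial monodromy around $S$ and around $\Pi$. So its cohomology agrees with its compactly supported cohomology, and since $U$ is affine, it lives in degree $3$. As $\chi(U)=4-9-3=-8$, we have $\dim H_a=8$. Moreover, $H_a$ is an eigenspace in the primitive cohomology of the normalized cyclic cover of $\bP^3$ defined by $F^a$, which has only quotient singularities. The $H_a$ therefore form a polarized complex variation of Hodge structure of weight $3$ over $\bA^\circ$.

\begin{proposition}\label{P:hodge}
We have $H_a=H_a^{2,1}\oplus H_a^{1,2}$, with $H_a^{2,1}=\bC\,\omega_a$ and $\dim H_a^{1,2}=7$.
\end{proposition}

\begin{proof}
On $\calO(-S)$ the connection has residues $1-a$ and $3a$, both in $(0,1)$. So the Hodge filtration is induced by the stupid filtration of $\Omega^\bullet(\log D)(-S)$ \cite[\S3]{EV}, and
$$
H_a^{p,q}=H^q\bigl(\bP^3,\Omega^p(\log D)(-3)\bigr).
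$$
Since $\Omega^3(\log D)\cong\calO$, the pieces of types $(3,0)$ and $(0,3)$ vanish, and $\Omega^2(\log D)\cong T(-\log D)$. The sequence
$$
0\to T(-\log D)\to T(-\log\Pi)\cong\calO(1)^{\oplus3}\to\calO_S(3)\to0
$$
gives $H^1(T(-\log D)(-3))\cong H^0(\calO_S)$. This proves the statement on dimensions.

The same sequence shows that multiplication by $f$ from $H^1(\Omega^2(\log D)(-S))$ to $H^1(\Omega^2(\log D))$ is zero, because $f$ annihilates $\calO_S$. Hence a class in $\mathbb H^3(\Omega^{\ge2}(\log D)(-S))$ maps to a class in $\mathbb H^3(\Omega^{\ge2}(\log D))$ that comes from $H^0(\Omega^3(\log D))=\bC\cdot\Omega/(fl)$. Restricting to $U$, we find $H_a^{2,1}=\bC\,\omega_a$.
\end{proof}

Let $\langle\ ,\ \rangle$ be the flat Hermitian form, with the sign that makes it positive on $H_a^{2,1}$. It has signature $(1,7)$. Put
$$
N_a(x)=\langle\omega_a,\omega_a\rangle=\|\omega_a\|^2 .
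$$
In a flat frame, $x\mapsto\omega_a$ is a multivalued holomorphic map $\widehat\calP_a\colon\bA^\circ\to\bC^{1,7}$. It is constant along $G$-orbits and homogeneous of bidegree $(-1-a,\,3a-1)$. Its projectivization is the period map $\calP_a$, with values in the ball $\bB^7$ of positive lines, and $\Gamma_a$ is the projective monodromy group.

\subsection{Differential of the period map}

\begin{proposition}\label{P:local}
The map $\widehat\calP_a$ is a submersion. Consequently $\calP_a$ is a local isomorphism from the orbifold $\calM$ to $\bB^7$.
\end{proposition}

\begin{proof}
Take $l=x_3$, so that $F$ is a cubic polynomial on $\bC^3$. Let $F_3$ be its leading form, which defines $E$. The derivative of $\omega_a$ in the direction of a polynomial $P$ of degree at most $3$ is a nonzero constant times $[P\,dx/F^2]$. We show that these classes span $H_a$.

For a polynomial vector field $A$ and an integer $j$ we have the relation
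\begin{equation}\label{E:relation}
\Bigl[\bigl(F\dv A-(j+a)A(F)\bigr)\frac{dx}{F^{j+1}}\Bigr]=0 .
\end{equation}
Since $(F=0)$ is smooth, every polynomial has the form $A(F)+BF$. So \eqref{E:relation} lowers the order of the pole, and every class can be written $[P\,dx/F^2]$.

Now use \eqref{E:relation} with $j=1$ to lower the degree of $P$. Let $e\ge4$. If $B$ is homogeneous of degree $e-3$ and $A$ is $B$ times the Euler field, the leading term of the numerator in \eqref{E:relation} is $(e-3-3a)BF_3$. So $BF_3$ is equivalent to a polynomial of lower degree. Since $E$ is smooth, any homogeneous $P$ of degree $e$ equals $A(F_3)$ for some homogeneous $A$. By \eqref{E:relation}, $(1+a)P$ is equivalent to $F_3\dv A$ plus terms of lower degree. This proves the first assertion. The second follows since $\dim\calM=7$.
\end{proof}

Let $g_a$ be the pull-back to $\calM$ of the invariant metric of $\bB^7$. By homogeneity, $\omega_a$ identifies $\lambda_a|_\calM$ with the Hodge bundle $H_a^{2,1}$, as $\bQ$-line bundles. So $N_a$ is a Hermitian metric on $\lambda_a|_\calM$. Explicitly, an invariant $P$ of bidegree $m(1+a,1-3a)$ has squared norm $|P|^2N_a^m$. The curvature of this metric is a positive multiple of the K\"ahler form of $g_a$. In particular $-\log N_a$ is plurisubharmonic on $\bA^\circ$.

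We can also compute the Jacobian. The kernel of $d\widehat\calP_a$ is spanned by $\mathfrak{sl}_4$ and the vector field $(1-3a)\,f\partial_f-(1+a)\,l\partial_l$. Contracting the standard volume form of $\bA$ with these $16$ vector fields gives a holomorphic $8$-form $\theta$ on $\bA$. It does not vanish at any stable pair. Put
\begin{equation}\label{E:alpha}
\alpha_S=\tfrac12-a,\qquad \alpha_E=2a .
\end{equation}

\begin{lemma}\label{L:jacobian}
Up to a nonzero constant, $\widehat\calP_a^{\,*}(dz_0\wedge\dots\wedge dz_7)=\Delta_S^{\alpha_S-1}\Delta_E^{\alpha_E-1}\,\theta$.
\end{lemma}

\begin{proof}
The left side and $\theta$ have the same $16$-dimensional kernel, so their ratio is a nowhere vanishing multivalued function on $\bA^\circ$. The group $H_1(\bA^\circ,\bZ)$ is generated by the two meridians. By quasi-unipotence and regularity of the Gauss--Manin connection, the ratio is therefore $\Delta_S^p\Delta_E^q$ times a unit on $\bA$, with $p,q\in\bQ$. The unit is bihomogeneous, hence constant. Comparing degrees in $f$ and in $l$ gives
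$$
-8(1+a)=32p+12q+20,\qquad -8(1-3a)=12q+4 .
$$
Thus $q=2a-1$ and $p=-\frac12-a$.
\end{proof}

\subsection{The value $a=1/6$ and Eckardt cubics}
The only fact that we need about this special value is the following.

\begin{lemma}\label{L:sixth}
Suppose that $S$ has at worst $A_1$ and $A_2$ singularities, that those on $\Pi$ are of type $A_1$, and that $E$ is at worst nodal. Then $H_{1/6}$ has finite monodromy along every one-parameter smoothing of $(f,l)$.
\end{lemma}

\begin{proof}
Consider the cubic fourfold $W=(f+lx_4^2+x_5^3=0)$, first for a smooth pair. Let $\widetilde U\to U$ be the cover $y^6=fl^3$, and let $Z$ be the affine elliptic curve $w^2+v^3=-1$. The formulas $x_4=y^3w/l^2$ and $x_5=y^2v/l$ identify the part of $W$ over $U$ with $(\widetilde U\times Z)/\mu_6$. The characters of $\mu_6$ on $H^1(Z)=H^1_c(Z)$ are the two primitive ones. By the K\"unneth formula, $H_{1/6}$ lies in the image of $H^4_c\to H^4$ for this open subset of $W$. So it is a subquotient of the local system $H^4(W,\bC)$.

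Now take a pair as in the statement. Near a node of $E$ there are local coordinates in which $f=yz+g(l)$, where $g$ vanishes to order $1$ or $2$. Over this point the Eckardt cubic threefold $f+lx_4^2=0$ has two $A_1$ points or one $A_3$ point, respectively. Its other singularities are suspensions of those of $S-\Pi$. Hence $W$ has only singularities of types $A_2$, $D_4$ and $E_6$. Since $W$ has even dimension, the monodromy of any smoothing lies in a product of finite Weyl groups.
\end{proof}

\section{The Hodge norm via projection from a point}\label{S:norm}

In this section we express $N_a$ as the integral of a positive density, using the plane curves of \cite[\S2.1.1, \S3]{CMZ}.

\subsection{The integral formula}
Let $p=[0,0,0,1]$ be a smooth point of $E$ lying on no line of $S$. Then
$$
f=kx_3^2+2qx_3+c,
$$
where $k,q,c$, and also $l$, are forms in $x_0,x_1,x_2$, and $k,q,c$ have no common zero. Put $\delta=q^2-kc$, and consider the plane curves
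$$
C=(\delta=0),\qquad K=(k=0),\qquad L=(l=0).
$$
The quartic $C$ is smooth along its bitangent $K$. Away from $K$, the surface $S$ is the double cover $(kx_3+q)^2=\delta$. So the singular points of $C$ correspond to those of $S$ and have the same types. The divisor $C|_L$ is the branch divisor of the projection $E\to L$.

\begin{proposition}\label{P:integral}
After rescaling $\langle\ ,\ \rangle$ by a positive constant depending only on $a$, we have, for every smooth pair and every $p$ as above,
\begin{equation}\label{E:integral}
N_a(f,l)=\int_{\bP^2}\frac{|k|^{2a}}{|\delta|^{1+2a}\,|l|^{2-6a}}\ \Omega_2\wedge\overline\Omega_2,
\end{equation}
where $\Omega_2$ is the standard generator of $K_{\bP^2}(3)$.
\end{proposition}

\begin{proof}
The curves $C$ and $L$ are smooth and transverse, so the integral converges and is continuous in $(f,l)$. We may therefore work over any dense Zariski open subset $\bA'$ of the linear space of pairs with $f(p)=l(p)=0$.

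Let $T^\circ$ be the finite \'etale cover of $\bP^2-(C\cup K\cup L)$ obtained by adjoining $(\delta/l^4)^{1/2}$ and $(\delta/kl^3)^a$. The form
$$
\eta=k^a\,\delta^{-1/2-a}\,l^{3a-1}\,\Omega_2
$$
is single valued on $T^\circ$. It is square integrable, so it extends to a holomorphic form on a smooth projective compactification $T$. The integral in \eqref{E:integral} is a constant multiple of $\int_T\eta\wedge\overline\eta$. Let $Q\subset H^2(T,\bC)$ be the orthogonal complement of the components of $T-T^\circ$. It contains $[\eta]$, and it injects into $H^2(T^\circ,\bC)$ by the Hodge index theorem. After shrinking $\bA'$, all these groups form local systems.

The substitution $x_3=(-q+u\delta^{1/2})/k$ gives $f=(u^2-1)\delta/k$, and
$$
\omega_a=\pm\,\eta\wedge(u^2-1)^{-1-a}\,du .
$$
Integration in $u$ over a Pochhammer cycle around $\pm1$ thus defines a morphism of local systems $H_a\to H^2(T^\circ,\bC)$. It sends $\omega_a$ to a constant multiple of $[\eta]$, and the constant is nonzero because the beta value $B(-a,-a)$ is.

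Every pair near a point of $\bA'$ can be moved into $\bA'$ by an element of $G$ near the identity. So by Proposition \ref{P:local}, the vectors $\omega_a$ over $\bA'$ fill an open subset of $\bC^{1,7}$. This has two consequences. First, the morphism above takes values in $Q$. Pulling back the intersection form, we obtain a flat Hermitian form on $H_a|_{\bA'}$ whose value on $\omega_a$ is the integral in \eqref{E:integral}. Second, $H_a|_{\bA'}$ is irreducible. Indeed, it is a direct sum of subvariations with irreducible monodromy \cite[Prop.~1.13]{Deligne}, and the line $H_a^{2,1}$ lies in one of them, which must then be everything. By Schur's lemma the two flat Hermitian forms are proportional.
\end{proof}

We keep this normalization. H\"older's inequality applied to \eqref{E:integral} gives:

\begin{corollary}\label{C:convex}
For every $x\in\bA^\circ$, the function $a\mapsto\log N_a(x)$ is convex. \qed
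\end{corollary}

\subsection{Pairs with an irreducible plane section}

\begin{lemma}\label{L:bounds}
Let $x$ be a pair such that $S$ has at worst ADE singularities and $E$ is integral.
\begin{enumerate}
\item Near $x$, the function $N_a$ is bounded below by a positive constant.
\item It is bounded above near $x$ if $E$ is smooth and all singularities of $S$ have $h<1/a$, or if $S$ is smooth and $E$ is nodal.
\item It tends to $\infty$ at $x$ if $S$ has a singularity with $h\ge1/a$, or an $A_2$ point on $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $S$ contains finitely many lines, so a general $p\in E$ is as above. It deforms with the pair. Hence \eqref{E:integral} computes $N_a$ near $x$, with $k,\delta,l$ varying holomorphically. By Fatou's lemma, $\liminf N_a$ at $x$ is at least the value of the integral at $x$. This gives (1).

A simple curve singularity has log canonical threshold $\frac12+\frac1h$. In the first case of (2), $L$ is transverse to $C$. In the second, $C$ is smooth and $L$ is simply tangent to it at one point, and $(\frac12+a)+(1-3a)<\frac32$. In both cases the pair
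$$
\bigl(\bP^2,\ (\tfrac12+a)C+(1-3a)L\bigr)
$$
is klt. As $|k|^{2a}$ is bounded, (2) follows from the continuity of convergent integrals of this type in holomorphic families \cite[Thm.~0.2(2)]{DK}.

In (3) this pair fails to be klt at a point off $K$, so the integral at $x$ diverges. This is clear if $h\ge1/a$. If $L$ passes through an ordinary cusp of $C$, then the blow-up with weights $(2,3)$ has log discrepancy at most $5-6(\frac12+a)-2(1-3a)=0$.
\end{proof}

\begin{corollary}\label{C:cusps}
The function $N_a$ is bounded below by a positive constant near every point of $\bA$. The norm of a local generator of $\lambda_a$ tends to $\infty$ at every cusp of $\Mbar_a$.
\end{corollary}

\begin{proof}
By Lemma \ref{L:bounds}(1), the plurisubharmonic function $\varphi=-\log N_a$ is locally bounded above outside a closed algebraic subset of codimension $2$. So it extends to a plurisubharmonic function on $\bA$. This proves the first assertion.

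By Lemmas \ref{L:reps} and \ref{L:bounds}(3), each cusp has a representative $x$ with $\varphi(x)=-\infty$. A one-parameter subgroup of $G\times(\bC^*)^2$ degenerates $x$ to a polystable representative $x'$. On the resulting copy of $\bC$ we have $\varphi=-\infty$ away from the origin, and hence also $\varphi(x')=-\infty$. By upper semicontinuity, $N_a\to\infty$ at $x'$. Finally, every neighborhood of a polystable point maps onto a neighborhood of its image in the quotient.
\end{proof}

\section{Degenerations and the Hodge bundle}\label{S:deg}

Our goal in this section is to prove that $\lambda_a$ is the canonical extension of the Hodge bundle, and that infinite monodromy occurs exactly at the cusps.

\subsection{One-parameter degenerations}
An \emph{arc} is a holomorphic map $\gamma$ from a disc to $\bA$, with $\gamma(s)\in\bA^\circ$ for $s\ne0$, such that both forms in the \emph{center} $\gamma(0)$ are nonzero. By semistable reduction, a disc in $\Mbar_a$ whose punctured disc lies in $\calM$ lifts, after a finite base change, to an arc with $a$-semistable center. Let $T_a$ be the monodromy of $H_a$ along $\gamma$.

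\begin{lemma}\label{L:arcs}
There are $\nu_a(\gamma)\in\bQ_{\ge0}$ and $\kappa_a(\gamma)\in\{0,1\}$ such that
$$
N_a(\gamma(s))\asymp|s|^{-2\nu_a(\gamma)}\,(-\log|s|)^{\kappa_a(\gamma)} .
$$
They have the following properties.
\begin{enumerate}
\item We have $\kappa_a=1$ if and only if $T_a$ has infinite order. In that case $T_a$ has exactly one nontrivial Jordan block. It has size $2$, and its eigenvalue is $1$ if and only if $\nu_a\in\bZ$.
\item The function $a\mapsto\nu_a$ is convex, hence continuous. On an open interval where it vanishes, $\kappa_a$ is constant.
\item If the center is $a$-unstable, then $\nu_a>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make a base change $s=u^m$ such that $T_a^m=e^R$ is unipotent, and apply \cite{Schmid}. There are only two Hodge types, so $R^2=0$, and the limit Hodge line maps onto $H_a/\ker R$. Thus $R$ has rank at most $1$. A generator of the extended Hodge line bundle has squared norm $\asymp1$ if $R=0$, and $\asymp-\log|u|$ otherwise. By regularity, $\omega_a$ is $u^{-m\nu_a}$ times such a generator, for some integer $m\nu_a$. We have $\nu_a\ge0$ by Corollary \ref{C:cusps}.

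The deck group acts on the central fiber of the canonical extension through the semisimple part of $T_a$. It fixes $\omega_a$, so it acts on the limit Hodge line with eigenvalue $e^{\pm2\pi i\nu_a}$. If $R\ne0$, this line is not killed by $R$, so it lies in the generalized eigenspace containing the Jordan block. This proves (1).

By Corollary \ref{C:convex}, $\nu_a$ is convex, and $\kappa_a$ is convex on any interval where $\nu_a=0$. A convex function on the rational points of an open interval is continuous. This gives (2).

For (3), choose after base change an arc $\gamma'$ with semistable center that induces the same punctured disc in $\calM$. Choose an invariant $P$ of bidegree $m(1+a,1-3a)$ with $P(\gamma'(0))\ne0$. Since $|P|^2N_a^m$ is a function on $\calM$ and $P(\gamma(0))=0$, we get $\nu_a(\gamma)=\nu_a(\gamma')+\frac1m\ord_0(P\circ\gamma)>0$.
\end{proof}

\subsection{The Hodge bundle on a common resolution}
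Over a dense open subset of $\calM$, the universal $\bP^3$-bundle contains a relative plane, so it is Zariski locally trivial. Hence $\bA^\circ\to\calM$ has a rational section. There are only finitely many distinct quotients $\Mbar_a$. So we can choose a smooth projective variety $Y$ and a simple normal crossing divisor $\partial\subset Y$ with the following properties. The complement $Y-\partial$ is an open subset of $\calM$ on which the section is defined, and the natural maps
$$
\pi_a\colon Y\longrightarrow\Mbar_a\qquad(0\le a\le1/3)
$$
are morphisms. Their targets are normal and their general fibers are irreducible, so all their fibers are connected.

For $0<a<1/3$, pull $H_a$ back to $Y-\partial$. Choose a smooth finite cover $Y_a\to Y$ on which the preimage of $\partial$ has normal crossings and the local monodromies are unipotent \cite[Thm.~17]{Kawamata}. Let $\calF_a$ be the canonical extension of $H_a^{2,1}$ to $Y_a$. It is nef \cite{Kawamata,FFS}. The identification of $H_a^{2,1}$ with $\lambda_a$ exhibits $\calF_a$ as the pull-back of
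\begin{equation}\label{E:nef}
\pi_a^*\lambda_a-B_a,
\end{equation}
where $B_a$ is the $\bQ$-divisor supported on $\partial$ whose coefficients are the orders of growth of the norm of a local generator of $\pi_a^*\lambda_a$. In particular the class \eqref{E:nef} is nef.

Call an arc \emph{general} if its punctured disc maps to $Y-\partial$, and let $\bar\gamma$ be the induced disc in $Y$. Every pair is the center of a general arc. Canonical extensions with unipotent monodromy commute with pull-back, so
\begin{equation}\label{E:order}
\ord_0\bar\gamma^*B_a=\nu_a(\gamma)\qquad\text{if $\gamma$ is general and $\gamma(0)$ is $a$-semistable.}
\end{equation}
Applying this to discs transverse to $\partial$, we see that $B_a$ is effective.

\begin{proposition}\label{P:B}
We have $B_a=0$ for all $0<a<1/3$.
\end{proposition}

\begin{proof}
\emph{Step 1: the support is a union of fibers.} We first define $B_0$ and $B_{1/3}$. Semistability is constant on the chamber $(0,\frac1{12})$. So on this chamber the coefficients of $B_a$ are convex in $a$, by \eqref{E:order} and Lemma \ref{L:arcs}(2). The class $\pi_a^*\lambda_a$ is an affine function of $a$ there, with limit $\pi_0^*\lambda_0$. The coefficients are bounded, because $B_a$ is effective and \eqref{E:nef} is nef. Hence $B_a$ converges to an effective $\mathbb R$-divisor $B_0$ as $a\to0$. We define $B_{1/3}$ in the same way. Then \eqref{E:nef} is nef for all $0\le a\le1/3$.

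It follows that every fiber of $\pi_a$ is either disjoint from $\Supp B_a$ or contained in it. Otherwise, being connected, the fiber would contain a curve having positive intersection with $B_a$, and \eqref{E:nef} would be negative on this curve.

\emph{Step 2: $B_0=B_{1/3}=0$.} Every point of $\Mbar_0$ is the image of a pair with $S$ smooth and $E$ either smooth or integral and nodal. Let $\gamma$ be a general arc centered at such a pair. The center is stable for all $a$, and $\nu_a(\gamma)=0$ by Lemma \ref{L:bounds}(2). By \eqref{E:order}, the components of $\partial$ through $\bar\gamma(0)$ have coefficient zero in every $B_a$, hence in $B_0$. So no fiber of $\pi_0$ is contained in $\Supp B_0$, and $B_0=0$ by Step 1. The same argument applies to $B_{1/3}$, using pairs with $E$ smooth and $S$ having at worst $A_1$ and $A_2$ singularities.

\emph{Step 3: $\Supp B_a$ does not meet the fibers over the cusps.} By Step 1 and \eqref{E:order}, it suffices to find, for each cusp, one general arc with $\nu_a=0$ whose center represents that cusp.

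The pair $x_\infty$ is semistable for all $a$. For a general arc centered there, $\nu_a$ is convex and nonnegative on $(0,1/3)$, and it tends to $0$ at both ends by Step 2. So it vanishes identically.

For any other cusp of $\Mbar_a$, take a general arc centered at the representative of Lemma \ref{L:reps}. By Lemma \ref{L:bounds}(2) we have $\nu_{a'}=0$ for all $a'<a$. By continuity, $\nu_a=0$.

\emph{Step 4: conclusion.} Fix $a$ and a component $Z$ of $\partial$. Lift a disc transverse to $Z$ at a general point, after base change, to an arc $\gamma$ with $a$-semistable center $x$. For $a'\in J(x)\cap(0,1/3)$, the coefficient of $Z$ in $B_{a'}$ is a fixed positive multiple of $\nu_{a'}(\gamma)$. So it is a nonnegative convex function of $a'$. If an end of $J(x)$ is $0$ or $1/3$, this function tends to zero there by Step 2. At any other end, $x$ is strictly semistable, so $Z$ meets the fiber over a cusp, and the coefficient vanishes by Step 3. Hence it vanishes on all of $J(x)$, in particular at $a$.
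\end{proof}

\subsection{Infinite monodromy}

\begin{proposition}\label{P:monodromy}
The preimage under $\pi_a$ of the set of cusps is the union of those components of $\partial$ around which $H_a$ has infinite monodromy.
\end{proposition}

\begin{proof}
Suppose that $y\in Y$ lies on no such component. Then the variation extends across the points of $Y_a$ over $y$. By Proposition \ref{P:B}, a generator of $\pi_a^*\lambda_a$ has bounded norm near $y$. So $\pi_a(y)$ is not a cusp, by Corollary \ref{C:cusps}.

Conversely, suppose that a component with infinite monodromy meets $\pi_a^{-1}(\calM_a)$. Then there is a general arc $\gamma$ with $a$-stable center $x$ and $\kappa_a(\gamma)=1$. The number $a$ is interior to $J(x)$. By Proposition \ref{P:B} and Lemma \ref{L:arcs}(2), we have $\nu_{a'}=0$ and $\kappa_{a'}=1$ for all $a'$ in the interior of $J(x)$. For these infinitely many values, $T_{a'}$ has a nontrivial Jordan block with eigenvalue $1$; that is,
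\begin{equation}\label{E:rank}
\operatorname{rank}(T_{a'}-1)>\operatorname{rank}(T_{a'}-1)^2 .
\end{equation}

The monodromy along $\gamma$ acts on the homology of the infinite cyclic cover of $U$ defined by $F$, which is a finitely generated $\bC[z^{\pm1}]$-module. With finitely many exceptions, its specialization at $z=e^{2\pi ia'}$ is dual to $H_{a'}$. So the $T_{a'}$ are specializations of a single matrix over $\bC(z)$, and \eqref{E:rank} holds for all but finitely many $a'\in(0,1/3)$. For these values $\nu_{a'}$ is an integer, by Lemma \ref{L:arcs}(1). By continuity, $\nu_{a'}=0$ on all of $(0,1/3)$.

By Lemma \ref{L:arcs}(3) it follows that $J(x)=[0,1/3]$. In particular $\kappa_{1/6}(\gamma)=1$. On the other hand, $x$ is semistable at $0$ and at $1/3$, and stable at $a$. By Theorem \ref{T:GMG} it satisfies the hypotheses of Lemma \ref{L:sixth}, so $T_{1/6}$ has finite order. This is a contradiction.
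\end{proof}

Write $\pi\colon Y_a\to\Mbar_a$ for the composite map, and put $Y_a^\circ=\pi^{-1}(\calM_a)$. We have shown that the variation extends over $Y_a^\circ$, that it has infinite monodromy around every component of the complement, and that
\begin{equation}\label{E:F}
\calF_a=\pi^*\lambda_a .
\end{equation}

\begin{theorem}[Stability criterion]\label{T:criterion}
Let $\gamma$ be any arc. Then $(\nu_a,\kappa_a)=(0,0)$ if its center is $a$-stable, $(\nu_a,\kappa_a)=(0,1)$ if its center is strictly $a$-semistable, and $\nu_a>0$ if its center is $a$-unstable.
\end{theorem}

\begin{proof}
The last case is Lemma \ref{L:arcs}(3). In the other cases, the induced disc in $\Mbar_a$ lifts after base change to $Y_a$, with punctured disc in $Y_a^\circ$. So $\nu_a=0$ by \eqref{E:F}. The norm is bounded if the origin maps to $Y_a^\circ$, and it is unbounded otherwise by Corollary \ref{C:cusps}.
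\end{proof}

\section{The metric completion}\label{S:completion}

We now prove Theorem \ref{T:main1}. The period map extends to a multivalued holomorphic map on $Y_a^\circ$, and $g_a$ pulls back to a smooth semipositive Hermitian form there. We use the fact that the Chern form of the Hodge metric computes the intersection numbers of the canonical extension \cite[Cor.~5.23]{CKS}, \cite[Thm.~5.20]{Kollar}.

\subsection{Fibers of the extended period map}

\begin{lemma}\label{L:null}
The period map is locally constant on the fibers of $\pi$ in $Y_a^\circ$. Conversely, an irreducible germ of an analytic curve in $Y_a^\circ$ on which the period map is constant lies in a fiber of $\pi$.
\end{lemma}

\begin{proof}
By \eqref{E:F}, the semipositive Chern form has integral zero over every curve in a fiber of $\pi$. The fibers are projective, so this gives the first assertion.

For the second, let $Z\subset Y_a^\circ$ be the Zariski closure of the germ. Apply the quoted fact on a smooth projective model of $Z$. It shows that the generic rank of $\calP_a|_Z$ is the numerical dimension of $\calF_a$ on that model, which is $\dim\pi(Z)$ because $\lambda_a$ is ample. The differential of the period map is algebraic. So, by the first assertion, $d\calP_a|_Z$ and $d\pi|_Z$ have the same kernel on a dense Zariski open subset of $Z$. The germ meets this subset, and hence $\pi$ is constant on it.
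\end{proof}

\subsection{Proof of the uniformization theorem}

\begin{theorem}\label{T:completion}
The metric $g_a$ has finite volume, and the identity of $\calM$ extends to a homeomorphism from the metric completion of $(\calM,g_a)$ onto $\calM_a$.
\end{theorem}

\begin{proof}
By \eqref{E:F}, the volume is a constant multiple of $\lambda_a^7$, so it is finite. For the second assertion we prove three statements.
\begin{enumerate}
\item[(i)] Every $x\in\calM_a$ has neighborhoods $W$ for which $W\cap\calM$ has arbitrarily small diameter.
\item[(ii)] For every neighborhood $W$ of $x\in\calM_a$, there is a smaller one $W'$ such that $W'\cap\calM$ is at positive distance from $\calM-W$.
\item[(iii)] Bounded subsets of $\calM$ are relatively compact in $\calM_a$.
\end{enumerate}
By (iii) and (ii), a Cauchy sequence converges in $\calM_a$. By (i), a sequence in $\calM$ that converges in $\calM_a$ is Cauchy. By (i) and (ii), the resulting map from the completion to $\calM_a$ is bijective and bicontinuous. In what follows, paths may be perturbed off any divisor with an arbitrarily small change in length. This lets us pass between paths in $\calM$, in $Y-\partial$, and in $Y_a^\circ$.

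(i) Let $\Phi$ be a connected component of $\pi^{-1}(x)$. By Lemma \ref{L:null}, it has diameter zero for the pseudo-distance on $Y_a^\circ$. This pseudo-distance is continuous, so $\Phi$ has neighborhoods of arbitrarily small diameter. Their images are neighborhoods of $x$, because the finite map in the Stein factorization of $\pi$ has normal target and is therefore open.

(ii) For $y\in\pi^{-1}(x)$ consider the germ at $y$ of the function $y'\mapsto\operatorname{dist}_{\bB^7}(\calP_a(y'),\calP_a(y))$. It does not depend on the local branch of $\calP_a$. Since $\calP_a$ is locally constant on the compact set $\pi^{-1}(x)$, these germs glue to a continuous function $\rho$ on a neighborhood of that set. The variation of $\rho$ along a path is at most the length of the path. By Lemma \ref{L:null}, after shrinking the neighborhood, $\rho$ vanishes exactly on $\pi^{-1}(x)$.

For small $W$ we therefore have $\rho\ge2\epsilon>0$ on the boundary of $\pi^{-1}(W)$. Choose $W'$ with $\rho\le\epsilon$ on $\pi^{-1}(W')$. A path from $W'$ that leaves $W$ then has length at least $\epsilon$.

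(iii) Let $x$ be a cusp. We work on $Y$. By Proposition \ref{P:monodromy}, each $y\in\pi_a^{-1}(x)$ lies on a component of $\partial$ with infinite monodromy. The logarithm of the unipotent part of that monodromy has the form
$$
v\mapsto\pm i\langle v,e\rangle e
$$
with $e$ isotropic. In signature $(1,7)$, two such operators commute only if their vectors $e$ are proportional. So the lines $\bC e$ glue to a rank one local subsystem of $H_a$ on $\pi_a^{-1}(W)-\partial$, for a small neighborhood $W$ of $x$.

The absolute value of its monodromy character is trivial on the meridians of $\partial$, by quasi-unipotence. So it defines a class in $H^1(\pi_a^{-1}(W),\mathbb R)$. The variety $\Mbar_a$ has rational singularities \cite{Boutot}, and the exponential sequence gives $R^1\pi_{a*}\bZ\subset R^1\pi_{a*}\calO_Y=0$. After shrinking $W$, we may therefore choose a flat generator $e$ that is well defined up to scalars of modulus one. The function
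$$
b=\log\frac{\langle\omega_a,\omega_a\rangle}{|\langle\omega_a,e\rangle|^2}
$$
is then single valued. Locally it is the pull-back of a Busemann function on $\bB^7$, so its gradient for $g_a$ is bounded.

Let $(s=0)$ be a component of $\partial$ through $y$ with infinite monodromy. By the Schwarz lemma, a fixed unipotent power of this monodromy moves the period point by a distance $O(1/|\log|s||)$, uniformly near $y$. This displacement tends to zero only if $b\to\infty$. Hence $b\to\infty$ at $x$. On the other hand, $b$ extends continuously to $Y_a^\circ\cap\pi^{-1}(W)$, so it is bounded on the boundary of a smaller neighborhood of $x$. Thus the distance from a fixed point of $\calM$ tends to infinity at $x$. This proves (iii).
\end{proof}

\subsection{Cone angles}
Recall the numbers $\alpha_S,\alpha_E\in(0,1)$ from \eqref{E:alpha}.

\begin{proposition}\label{P:angles}
Let $x$ be an $a$-stable pair at which $D_S\cup D_E$ is smooth, with local equation $s$. Let $\alpha=\alpha_S$ if $x\in D_S$, and $\alpha=\alpha_E$ if $x\in D_E$. The local monodromy is a complex reflection in a negative vector, with eigenvalue $e^{2\pi i\alpha}$. In a suitable orthonormal frame,
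$$
\widehat\calP_a=(z_0,\dots,z_6,\ s^\alpha u),
$$
where the $z_j$ are holomorphic, $u$ is a unit, and $dz_0\wedge\dots\wedge dz_6\wedge ds\neq0$ at $x$.
\end{proposition}

\begin{proof}
By Theorem \ref{T:criterion}, the local monodromy $T$ has finite order, and $\widehat\calP_a$ extends holomorphically, with positive values, after adjoining a root of $s$. Its values on $(s=0)$ are fixed by $T$. By Lemma \ref{L:null}, $\calP_a$ has generic rank $6$ on $(s=0)$. So $T$ fixes a subspace of dimension at least $7$ containing a positive vector. Lemma \ref{L:jacobian} gives $\det T=e^{2\pi i\alpha}$. This proves the first assertion, and shows that $\widehat\calP_a$ has the stated form with $u$ holomorphic. Its Jacobian form is then
$$
s^{\alpha-1}\,dz_0\wedge\dots\wedge dz_6\wedge(\alpha u\,ds+s\,du).
$$
The remaining assertions follow from Lemma \ref{L:jacobian}, since $\theta(x)\ne0$.
\end{proof}

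A general pair in $D_S$ or $D_E$ has no automorphisms. So the cone angles in $\calM_a$ are $2\pi\alpha_S$ and $2\pi\alpha_E$, and Theorem \ref{T:main1} is proved.

\section{Ball quotients}\label{S:ball}

In this section we prove Theorem \ref{T:main3}. We have $(\alpha_S,\alpha_E)=(\frac13,\frac13)$ for $a=\frac16$, and $(\alpha_S,\alpha_E)=(\frac14,\frac12)$ for $a=\frac14$.

\subsection{Global Torelli theorem for $a=1/6$ and $a=1/4$}

\begin{theorem}\label{T:ball}
For $a=1/6$ and $a=1/4$, the group $\Gamma_a$ is an arithmetic lattice, and $\calP_a$ induces isomorphisms $\calM_a\cong\bB^7/\Gamma_a$ and $\Mbar_a\cong(\bB^7/\Gamma_a)^*$.
\end{theorem}

\begin{proof}
The rank one local system on $U$ is defined over $\bZ[e^{2\pi i/3}]$, respectively $\bZ[i]$. So the monodromy preserves a Hermitian lattice in $H_a$ over this ring. Hence $\Gamma_a$ is contained in an arithmetic group, and is discrete.

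By Theorem \ref{T:completion} and normality, $\calP_a$ extends to a holomorphic map $\Psi\colon\calM_a\to\bB^7/\Gamma_a$. Its fibers are discrete by Lemma \ref{L:null}. It is also proper. Indeed, we saw that along a sequence tending to a cusp, the period points are moved arbitrarily little by elements of $\Gamma_a$ of infinite order. For a discrete group this cannot happen over a compact subset of $\bB^7/\Gamma_a$. So $\Psi$ is finite and surjective.

Let $Z_0\subset\calM_a$ be the locus of pairs that have a nontrivial automorphism or are singular points of $D_S\cup D_E$. It has codimension at least $2$, since an automorphism imposes a condition on $S$ and a further condition on $\Pi$. Put $Z=\Psi^{-1}(\Psi(Z_0))$, and let $\bB'\subset\bB^7$ be the complement of the preimage of $\Psi(Z_0)$. Then $\bB'$ is simply connected.

Let $\widetilde\calM$ be the connected $\Gamma_a$-cover of $\calM-Z$ defined by the monodromy, completed to a branched cover of $\calM_a-Z$. Along each of the two divisors we have $\alpha=1/m$ for an integer $m$, and the cover is obtained locally by adjoining $s^{1/m}$. By Propositions \ref{P:local} and \ref{P:angles}, the period map $\widetilde\calM\to\bB'$ is a local isomorphism. It is proper, because $\Psi$ is proper and $\Gamma_a$ acts properly on $\bB^7$. So it is a covering, and hence an isomorphism. Thus $\Psi$ is a finite bimeromorphic map onto a normal space, and is an isomorphism.

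The volume is finite, so $\Gamma_a$ has finite index in the arithmetic group. Finally, $\Mbar_a$ and $(\bB^7/\Gamma_a)^*$ are normal projective varieties with finite boundary, and $\Psi$ identifies the ample class $\lambda_a$ with the automorphic line bundle. So their rings of sections agree, and $\Psi$ extends to an isomorphism between them.
\end{proof}

In particular, by Theorem \ref{T:GMG}(3), the Gaussian ball quotient has two cusps and the Eisenstein one has three. They are the K-moduli spaces with coefficients $c=2/11$ and $c=2/5$.

\subsection{The remaining monodromy groups}

\begin{theorem}\label{T:discrete}
If $a\ne\frac16,\frac14$, then $\Gamma_a$ is not discrete.
\end{theorem}

\begin{proof}
If $a<1/4$, put $\alpha=\alpha_S\in(\frac14,\frac12)$, and let $x$ be a pair with $E$ smooth whose surface has a single singular point, of type $A_3$. If $a>1/4$, put $\alpha=\alpha_E\in(\frac12,\frac23)$, and let $x$ be a pair with $S$ smooth for which $E$ is a conic with a tangent line. In both cases $\zeta=e^{2\pi i\alpha}$ has negative real part and order at least $4$.

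Near $x$, the space $\bA$ induces a versal deformation of the $A_3$ singularity of $S$, respectively of $E$ \cite[Lem.~3.3]{GMG}. So the local fundamental group of $\bA^\circ$ is the braid group on four strands. By Proposition \ref{P:angles}, its standard generators act by reflections
$$
r_j(v)=v-(\zeta-1)\langle v,e_j\rangle e_j,\qquad\langle e_j,e_j\rangle=-1\qquad(j=1,2,3).
$$

We claim that $r_1\ne r_3$. These are the local monodromies at a nearby pair $x'$ with two nodes, where the discriminant has local equation $s_1s_3=0$. The pair $x'$ is stable, so $\widehat\calP_a$ is bounded near it. If $r_1=r_3$, then $\widehat\calP_a=(z_0,\dots,z_6,(s_1s_3)^\alpha u)$ with $z_j$ and $u$ holomorphic. Its Jacobian form would be $(s_1s_3)^{\alpha-1}$ times a form vanishing at $x'$, contrary to Lemma \ref{L:jacobian}.

Since $r_1$ and $r_3$ commute, it follows that $\langle e_1,e_3\rangle=0$. The braid relations also show that $r_2$ differs from $r_1$ and $r_3$. For $j=1,3$, a direct computation gives
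$$
0=r_jr_2r_j-r_2r_jr_2=\bigl(\zeta+(\zeta-1)^2|\langle e_j,e_2\rangle|^2\bigr)(r_j-r_2).
$$
Hence $|\langle e_j,e_2\rangle|^2=|\zeta-1|^{-2}$, which lies strictly between $0$ and $\frac12$. So $e_1,e_2,e_3$ span a negative definite subspace of dimension $3$. The group generated by the $r_j$ acts irreducibly on this subspace, and trivially on its orthogonal complement.

If $\Gamma_a$ were discrete, this group would be finite. It would be an irreducible complex reflection group of rank $3$ containing two noncommuting reflections of order at least $4$. By the Shephard--Todd classification \cite{ST} there is no such group. In the imprimitive groups, the reflections of order greater than $2$ are diagonal, and in the primitive groups of rank $3$ every reflection has order $2$ or $3$.
\end{proof}

\end{document}
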